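# The quasineutral limit of the electron Vlasov–Poisson system under the Penrose condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the quasineutral limit of the Vlasov–Poisson system for electrons in Sobolev regularity and in every dimension. The data may be large, inhomogeneous and ill-prepared. The limit holds with rate $\varepsilon$ for as long as the limiting velocity profiles are Penrose stable, and a converse shows that this condition is needed. We also prove local well-posedness in Sobolev spaces for the limit system, the kinetic incompressible Euler equation. The main new tool is a symmetrizer: the inverse square root of the susceptibility.

## 1. Introduction

On $\mathbb T^d\times\mathbb R^d$, where $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ carries the normalized measure, consider
$$\partial_tf^\varepsilon+v\cdot\nabla_xf^\varepsilon+E^\varepsilon\cdot\nabla_vf^\varepsilon=0,\qquad E^\varepsilon=-\nabla\phi^\varepsilon,\qquad \varepsilon^2\operatorname{div}E^\varepsilon=\int f^\varepsilon dv-1.\tag{VP}$$
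The formal limit as $\varepsilon\to0$ is Brenier's kinetic incompressible Euler equation
$$\partial_tf+v\cdot\nabla_xf-\nabla P\cdot\nabla_vf=0,\qquad\int f\,dv=1.\tag{KE}$$

### Previous results

The limit has been justified in three settings.

* **Analytic data.** Grenier [7] proved it for short times and described the plasma oscillations. Han-Kwan and Iacobelli [10] allowed rough perturbations of such data that are at least exponentially small; see [14] for refinements and a recent survey.
* **Monokinetic limits.** See Brenier [5] and Masmoudi [16].
* **Homogeneous, symmetric, one-bump profiles in dimension one.** This is due to Han-Kwan and Hauray [9], who also showed that their method cannot reach non-stationary solutions. Grenier [8] sketched an argument for one-bump profiles in dimension one.

The limit fails near Penrose unstable homogeneous profiles [9, 2]. Equation (KE) has local analytic solutions [7, 4], and is ill-posed in Sobolev spaces near unstable profiles [11, 1].

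For the *ion* model, where $\phi-\varepsilon^2\Delta\phi=\int f\,dv-1$, Han-Kwan and Rousset [12] proved the limit for general Penrose stable Sobolev data. They left the electron case open, since it combines kinetic instabilities with large fast oscillations. To my knowledge that case has remained open, as has the Sobolev well-posedness of (KE) for stable data. This paper treats both.

### Results

For a profile $\mu(v)$ with $\int\mu=1$, put $\hat\mu(\eta)=\int e^{-i\eta\cdot v}\mu\,dv$ and define the susceptibility
$$\chi_\mu(\lambda,k)=\int\frac{\mu(v)\,dv}{(\lambda+ik\cdot v)^2}=\int_0^\infty e^{-\lambda r}\,r\hat\mu(rk)\,dr,\qquad \operatorname{Re}\lambda>0,\ k\in\mathbb R^d.$$
It is homogeneous of degree $-2$ and extends to $\operatorname{Re}\lambda=0$ away from the origin. We use two conditions.

* **(P0)** $\chi_\mu(\lambda,k)\ne0$ for $\operatorname{Re}\lambda\ge0$, $|k|=1$.
* **(P1)** $1+\chi_\mu(\lambda,k)\neq0$ for $\operatorname{Re}\lambda>0$, $k\in\mathbb R^d$.

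Condition (P0) is the Penrose condition for (KE). Condition (P1) says that Vlasov–Poisson has no growing mode at any wavelength [17]. By homogeneity it means that $\chi_\mu\notin(-\infty,0)$ for $\operatorname{Re}\lambda>0$. We call $\mu$ *Penrose stable* if both hold.

Let $H^n_m$ be the space of functions with $\langle v\rangle^m\partial^\alpha_{x,v}f\in L^2$ for $|\alpha|\le n$, and let $\mathcal S=\bigcap_m H^m_m$. Put $\|g\|_*=\|\langle v\rangle^{d+3}g\|_{L^\infty}$ and $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$. Pressures are normalized to have zero mean.

**Theorem A (well-posedness).** *Let $m\ge m_0(d)$ and $f_0\in H^m_m$, with $\int f_0\,dv=1$ and $\operatorname{div}\int vf_0\,dv=0$. Assume that $f_0(x,\cdot)$ satisfies (P0) for every $x$. Then, for some $T>0$, (KE) has a unique solution with $f(0)=f_0$, $f\in C([-T,T];H^{m-1}_m)$ and $P\in L^2(-T,T;H^m)$. If $f_0\in\mathcal S$, then $f\in C^\infty([-T,T];\mathcal S)$.*

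**Theorem B (quasineutral limit).** *Given $d$ and $\Lambda$, there are integers $M,N$ with the following property. Let $f\in C(I;H^M_M)$ solve (KE) on an open interval $I\supset[0,T]$, with $T^2(1+\|\nabla^2P\|_\infty)\le\Lambda$. Assume that $f(t,x,\cdot)$ is Penrose stable for all $(t,x)\in I\times\mathbb T^d$. Consider nonnegative data of mass one,*
$$f_0^\varepsilon=f(0,x,v-U^{\rm in}(x))+\varepsilon h+\varepsilon^Nh',$$
*where $U^{\rm in}$ is a gradient and $\iint h=0$. The functions $U^{\rm in},h,h'$ may depend on $\varepsilon$, provided that $\|U^{\rm in}\|_{H^M}+\|h\|_{H^M_M}+\|h'\|_*$ stays bounded. Let $j=\int vf\,dv$, and let the complex gradient field $A$ solve*
$$\partial_tA+\mathbb Q(j\cdot\nabla A)=0,\qquad A(0)=U^{\rm in}-i\nabla\Delta^{-1}\!\int h\,dv .$$
*Then, for small $\varepsilon$, the solution of (VP) exists on $[0,T]$ and satisfies there*
$$\big\|f^\varepsilon(t)-f\big(t,x,v-\operatorname{Re}(Ae^{it/\varepsilon})\big)\big\|_*+\big\|\varepsilon E^\varepsilon(t)+\operatorname{Im}(Ae^{it/\varepsilon})\big\|_\infty\le C\varepsilon.\tag{1.1}$$

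For Schwartz solutions there is thus no restriction on $T$ other than stability. In particular, every Penrose stable Schwartz equilibrium is covered on every finite interval, without the symmetry or monotonicity required in [9]. The rough part $\varepsilon^Nh'$ of the data is only polynomially small. The equation for $A$ is the one found by Grenier [7].

**Theorem C (converse).** *Let $0\le f\in C^\infty(I;\mathcal S)$ solve (KE) near $t=0$ and satisfy (P0). Suppose that (P1) fails for $f(0,x,\cdot)$ at some $x$. Then for all $N\ge1$ and $\kappa\in(0,\frac12]$ there are a sequence $\varepsilon\to0$ and data $f_0^\varepsilon\ge0$, with $\int f_0^\varepsilon dv=1$ and $\|f_0^\varepsilon-f(0)\|_{H^N_N}\le\varepsilon^N$, such that*
$$\|\varepsilon E^\varepsilon(t)\|_\infty>\varepsilon^\kappa\quad\text{for some }t\le\sqrt\varepsilon .$$

For these data $A=0$, so (1.1) fails. Hence, for a nonnegative Schwartz solution satisfying (P0), the conclusion of Theorem B holds from every starting time if and only if (P1) holds at every $(t,x)$. Theorem C does not assert a deviation of order one.

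Condition (P1) is not open, so we also give a criterion on the initial datum. Let $M_\vartheta$ denote the centered Maxwellian of temperature $\vartheta$.

**Proposition D.** *Let $f_0\ge0$ be as in Theorem A.*

*(a) The solution is Penrose stable for all small $|t|$ if the following two conditions hold:*

* *$\chi_{f_0(x,\cdot)}(\lambda,k)\notin(-\infty,0]$ for all $x$, $\operatorname{Re}\lambda\ge0$ and $|k|=1$;*
* *$-v\cdot\nabla_vf_0\ge\max\big(d\,f_0,\ c|v||\nabla_{x,v}f_0|\big)$ for $|v|\ge R$, with some $c,R>0$.*

*(b) If $d=1$ and $f_0=M_{\vartheta(x)}$ with $\vartheta$ smooth, positive and nonconstant, then (P0) holds for small $|t|$, but (P1) fails for every small $t\neq0$.*

Theorems A and B with part (a) give the limit for short times under assumptions on the data alone, at a Sobolev index depending only on $d$. An example is
$$f_0=\big((1-\alpha)M_{\vartheta(x)}+\alpha M_{\vartheta_1}\big)(v-u(x)),\qquad0<\alpha\le1,\quad0<\vartheta(x)<\vartheta_1,\quad\operatorname{div}u=0,\tag{1.2}$$
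with $u$ and $\vartheta$ smooth and of any size. Part (b) contrasts with the ion model, where stability of the datum always persists for a short time [12].

### The idea

The linearized Poisson equation has symbol $|k|^2(\varepsilon^2+\chi)$. In [12] the corresponding symbol is uniformly elliptic. Here it nearly vanishes at the plasma frequencies $\lambda\approx\pm i/\varepsilon$.

We show that Penrose stability makes $b=\chi^{-1/2}$ an elliptic symbol of order one with $\operatorname{Re}b\ge\operatorname{Re}\lambda$. Then
$$b\,(\varepsilon^2+\chi)=\varepsilon^2b+b^{-1}$$
has positive real part for all $\varepsilon$ at once, and the sharp Gårding inequality gives a uniform estimate. This estimate tolerates $O(\varepsilon)$ perturbations with no regularity in time. A canonical change of variables reduces the plasma oscillations to such a perturbation.

## 2. Preliminaries

We write $|D|=(-\Delta_x)^{1/2}$. The operators $|D|^{-2}$ and $\Delta^{-1}$ annihilate constants. The Poisson bracket is $\{\mathsf H,g\}=\nabla_v\mathsf H\cdot\nabla_xg-\nabla_x\mathsf H\cdot\nabla_vg$.

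The word *smooth* means "having as many bounded derivatives and velocity moments as the argument uses". Each step uses finitely many. In Theorem B the number of steps is bounded in terms of $d$ and $\Lambda$, which determines $M$. We do not optimize $m_0$, $M$ or $N$.

### 2.1 Pseudodifferential calculus

Let $\zeta=(\lambda,k)$ with $\lambda=\gamma+i\tau$ and $\gamma\ge1$. On $\mathbb R\times\mathbb T^d$, let $\mathcal H^s$ be the space with norm
$$\|u\|_s=\big\||\zeta|^s\mathcal F_{t,x}(e^{-\gamma t}u)\big\|_{L^2}.$$
Thus $\|u\|_{s-1}\le\gamma^{-1}\|u\|_s$. A symbol $a(t,x,\zeta)$ belongs to $S^n$ if $|\partial_{t,x}^\alpha\partial_{\tau,k}^\beta a|\le C_{\alpha\beta}|\zeta|^{n-|\beta|}$. Put
$$\operatorname{Op}(a)=e^{\gamma t}a(t,x,\gamma+iD_t,D_x)e^{-\gamma t}.$$
An operator is *causal* if, for every $t_1$, it preserves the property of vanishing for $t<t_1$. Causal operators and causal inverses restrict to finite time intervals.

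The following facts hold uniformly in $\gamma$. For the first two see [13, Ch. 18] and [3, App. C].

* **(F1)** If $a\in S^n$ and $a'\in S^{n'}$, then $\operatorname{Op}(a)$ has order $n$, meaning that it maps $\mathcal H^{s+n}$ to $\mathcal H^s$. Moreover $\operatorname{Op}(a)\operatorname{Op}(a')-\operatorname{Op}(aa')$ has order $n+n'-1$.
* **(F2)** (Sharp Gårding.) If $a\in S^n$ and $\operatorname{Re}a\ge0$, then $\operatorname{Re}(\operatorname{Op}(a)u,u)_0\ge-C\|u\|^2_{(n-1)/2}$.
* **(F3)** (Paley–Wiener.) If $a\in S^n$ is holomorphic in $\lambda$, then $\operatorname{Op}(a)$ is causal.
* **(F4)** If $q(k)$ is Lipschitz and $a\in S^n$, then $[q(D_x),\operatorname{Op}(a)]$ has order $n$.

To prove (F4), expand $a=\sum_le^{il\cdot x}a_l(t,\zeta)$. The commutator is $\sum_le^{il\cdot x}(q(D_x+l)-q(D_x))\operatorname{Op}(a_l)$, and the $a_l$ decay rapidly in $l$.

### 2.2 Velocity averages

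**Lemma 1.** *Let $a(r,\eta)$ be smooth and rapidly decreasing in $\eta$, uniformly in $r\ge0$. For $\operatorname{Re}\lambda\ge1$ and integers $n\geq0$,*
$$\Big|\int_0^\infty e^{-\lambda r}r^na(r,rk)\,dr\Big|\le C|\zeta|^{-n-1}.$$

*Proof.* If $|k|\ge|\lambda|$, take absolute values. Otherwise integrate by parts $n+1$ times. The only boundary term is $n!\,a(0,0)\lambda^{-n-1}$. The derivative of order $n+1$ of $r^na(r,rk)$ is $O(\langle k\rangle\langle r\rangle^n\langle rk\rangle^{-2})$, and its integral against $e^{-r}$ is bounded. ∎

Each derivative in $\zeta$ brings down a factor $r$, so $\chi_\mu\in S^{-2}$. By homogeneity the bounds hold for all $\operatorname{Re}\lambda>0$. Hence $\chi_\mu$ extends smoothly to
$$\Omega=\{\zeta\ne0:\operatorname{Re}\lambda\ge0\},\qquad\text{with }\chi_\mu(\lambda,0)=\lambda^{-2}.$$

For a vector-valued amplitude $G$, define the causal operator
$$\mathcal T_G\psi(t,x)=\int_0^\infty\!\!\int G(t,r,x,\xi)\cdot\nabla\psi(t-r,x-r\xi)\,d\xi\,dr.$$
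Part (a) of the next lemma, and the straightening of characteristics that follows it, are ideas of [12].

**Lemma 2.** *(a) $\|\mathcal T_G\psi\|_0\le C\sup_{t,r}\big(e^{-\gamma r}\|G(t,r)\|_{W^{d+3,1}_{x,\xi}}\big)\|\psi\|_0$.*

*(b) If $G$ is smooth in all variables, then $\mathcal T_G=\operatorname{Op}(c+c')\cdot\nabla$, where*
$$c=\int\frac{G(t,0,x,\xi)}{\lambda+ik\cdot\xi}\,d\xi\in S^{-1},\qquad c'\in S^{-2}.$$

*Proof.* (a) Expand $G=\sum_le^{il\cdot x}G_l$. The $l$-th term maps the mode $k$ of $e^{-\gamma t}\psi$ to the mode $k+l$, with time kernel $e^{-\gamma r}ik\cdot\hat G_l(t,r,rk)$. This is bounded by the supremum in the statement times $C\langle l\rangle^{-d-1}|k|\langle rk\rangle^{-2}$. Apply Young's inequality in time and sum over $l$.

(b) Write $G=G|_{r=0}+rG'$ and apply Lemma 1. ∎

Suppose that $\partial_tg+\{\mathsf H,g\}=\nabla\psi\cdot B$ and $g(t_0)=0$, and extend $\psi$ by zero to $t<t_0$. Let $Z=(X,V)$ be the flow of $\mathsf H$, and define $\Psi$ by
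$$X(t-r;t,x,v)=x-r\Psi(t,r,x,v).$$
If $|\partial_v\Psi-\mathrm{Id}|\le\frac12$, then $v\mapsto\Psi$ is a diffeomorphism of $\mathbb R^d$. For a weight $\omega(v)$, Duhamel's formula then gives
$$\int\omega g\,dv=\mathcal T_{G_\omega}\psi,\qquad G_\omega(t,r,x,\Psi)=\frac{\omega(v)\,B(t-r,Z(t-r;t,x,v))}{\det\partial_v\Psi}.\tag{2.1}$$

### 2.3 The response operator

Set
$$L=(\partial_t+|D|)^2,\qquad\mathcal Mg=|D|^{-2}\int(|D|-v\cdot\nabla_x)^2g\,dv=\sum_\omega q_\omega(D_x)\int\omega g\,dv.$$
Here $\omega$ runs over the monomials of degree at most two, and the multipliers $q_\omega$ are homogeneous of degree zero. Since $|\lambda+|k||\ge|\zeta|$, the operator $L:\mathcal H^2\to\mathcal H^0$ has a bounded causal inverse.

**Lemma 3.** *Let $f(t,x,v)$ be smooth for $t\in\mathbb R$, with $\int f\,dv=1$, and let $\chi=\chi_{f(t,x,\cdot)}$. Let $G_\omega$ be smooth amplitudes with $G_\omega|_{r=0}=\omega\nabla_vf$, and put $\mathcal K=\sum_\omega q_\omega(D_x)\mathcal T_{G_\omega}$. Then $\mathrm{Id}-\mathcal K-L\operatorname{Op}(\chi)$ is causal and has order $-1$.*

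*Proof.* Write $\equiv$ for equality modulo operators of order $-1$. By Lemma 2(b),
$$\mathcal T_{G_\omega}\equiv\operatorname{div}\operatorname{Op}(c_\omega),\qquad c_\omega=\int\frac{\omega\nabla_vf}{\lambda+ik\cdot v}\,dv.$$
Since $kq_\omega(k)$ is Lipschitz, (F4) gives $\mathcal K\equiv\sum_\omega\operatorname{Op}(c_\omega)\cdot\nabla q_\omega(D_x)$. The symbol of this operator is
$$|k|^{-2}\int(|k|-ik\cdot v)^2\,\frac{ik\cdot\nabla_vf}{\lambda+ik\cdot v}\,dv=1-(\lambda+|k|)^2\chi .$$
To check this, write $|k|-ik\cdot v=(\lambda+|k|)-(\lambda+ik\cdot v)$, expand, and integrate by parts. Both sides vanish at $k=0$.

Thus $\mathrm{Id}-\mathcal K\equiv\operatorname{Op}(\chi)L$. By (F4), $[\partial_t+|D|,\operatorname{Op}(\chi)]$ has order $-2$, so $\operatorname{Op}(\chi)L\equiv L\operatorname{Op}(\chi)$. Causality follows from (F3). ∎

Now let $(f,P)$ be a smooth solution of (KE) on $I\supset[0,T]$, and put
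$$\delta=\tfrac12(1+\|\nabla^2P\|_\infty)^{-1/2}.$$
We extend $f$ and $P$ from $[0,T]$ to $\mathbb R$ by composing with a smooth map $\mathbb R\to I$ that is the identity on $[0,T]$ and is locally constant for large $|t|$. This preserves (P0) and (P1).

For the flow of $|v|^2/2+P$, the linearized Newton equation gives $|\partial_v\Psi-\mathrm{Id}|\le\sinh(1)-1<\frac14$ when $r\le2\delta$. Take $B=\nabla_vf$ in (2.1), and cut the amplitudes off between $r=\delta$ and $r=2\delta$. This defines an operator $\mathcal K$ as in Lemma 3, which we call the *response operator* of $f$. On any interval $[t_0,t_1]\subset[0,T]$ of length at most $\delta$,
$$\partial_tg+\{|v|^2/2+P,g\}=\nabla\psi\cdot\nabla_vf,\quad g(t_0)=0\quad\Longrightarrow\quad\mathcal Mg=\mathcal K\psi.\tag{2.2}$$

## 3. The square root of the susceptibility

Assume (P0). Then $\chi_\mu$ does not vanish on $\Omega$, which is star-shaped about $(1,0)$. So there is a unique smooth function $b$ on $\Omega$ with
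$$b^2=1/\chi_\mu,\qquad b(\lambda,0)=\lambda.$$
It is holomorphic in $\lambda$, homogeneous of degree one, and depends smoothly on parameters. Its gradient is therefore bounded, and
$$c|\zeta|\le|b|\le C|\zeta|,\qquad|b(\lambda,k)-\lambda|\le C|k|.\tag{3.1}$$

**Lemma 4.** *Under (P0), the following are equivalent:*

1. *(P1) holds;*
2. *$\operatorname{Re}b\ge0$ when $\operatorname{Re}\lambda=0$;*
3. *$\operatorname{Re}b\ge\operatorname{Re}\lambda$ on $\Omega$.*

*Proof.* Condition (P1) says exactly that $b\notin i\mathbb R$ for $\operatorname{Re}\lambda>0$, so 3 implies 1. If 1 holds, connectedness gives $\operatorname{Re}b>0$ for $\operatorname{Re}\lambda>0$, and 2 follows by continuity.

Assume 2 and fix $k\neq0$. By (3.1), $\operatorname{Re}(b-\lambda)$ is a bounded harmonic function on the right half-plane. Its boundary values are nonnegative, so it is nonnegative. ∎

Call an operator $\mathcal R$, possibly depending on $\varepsilon$, *admissible* if it is causal and
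$$\|\mathcal R\varphi\|_0\le C(\varepsilon\|\varphi\|_0+\|\varphi\|_{-1})$$
uniformly in $\varepsilon$ and $\gamma$.

**Proposition 5.** *Let $f,\chi,\mathcal K$ be as in Lemma 3, with $f$ locally constant in $t$ for large $|t|$. The following hold for $\gamma\ge\gamma_0$, where $\gamma_0$ and the constants are independent of $\varepsilon$ and $\gamma$.*

*(a) If (P0) holds for all $(t,x)$, then $\mathrm{Id}-\mathcal K$ has a bounded causal inverse on $\mathcal H^0$.*

*(b) If (P1) also holds for all $(t,x)$ and $\mathcal R$ is admissible, then*
$$\mathcal A=L(\varepsilon^2+\operatorname{Op}(\chi))+\mathcal R:\ \mathcal H^2\to\mathcal H^0$$
*has a causal inverse, and*
$$\gamma\big(\varepsilon\|\varphi\|_0+\|\varphi\|_{-1}\big)\le C\|\mathcal A\varphi\|_0.\tag{3.2}$$

*Proof.* (a) By compactness, $1/\chi\in S^2$. By Lemma 3 and (F1), the causal operator $\operatorname{Op}(1/\chi)L^{-1}$ inverts $\mathrm{Id}-\mathcal K$ on both sides up to errors of norm $O(1/\gamma)$. Use a Neumann series.

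(b) First let $\mathcal R=0$. Applying $\operatorname{Op}(b)L^{-1}$ and using (F1), we get
$$\varepsilon^2\operatorname{Op}(b)\varphi+\operatorname{Op}(1/b)\varphi=e,\qquad\|e\|_1\le C\big(\|\mathcal A\varphi\|_0+\|\varphi\|_{-1}\big).$$
By Lemma 4 and (3.1), the symbols $b-\gamma\in S^1$ and $1/b-c\gamma|\zeta|^{-2}\in S^{-1}$ have nonnegative real part for a small $c>0$. Pair the equation with $\varphi$ and apply (F2) to both symbols:
$$(\gamma-C)\varepsilon^2\|\varphi\|_0^2+(c\gamma-C)\|\varphi\|_{-1}^2\le\|e\|_1\|\varphi\|_{-1}.$$
For large $\gamma$ this proves (3.2) for every $\varepsilon\in(0,\infty)$.

Since $L\operatorname{Op}(\chi)$ is bounded on $\mathcal H^0$, we also have $\|\varphi\|_2\le C_\varepsilon\|\mathcal A\varphi\|_0$, locally uniformly in $\varepsilon>0$. For large $\varepsilon$, a Neumann series inverts $\mathcal A$. The method of continuity reaches any $\varepsilon>0$ through finitely many further Neumann series. All their terms are causal.

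Finally, an admissible $\mathcal R$ composed with this inverse has norm $O(1/\gamma)$ on $\mathcal H^0$. One more Neumann series gives the general case. ∎

## 4. The kinetic Euler equation

### 4.1 A pressure law

Let $f$ solve the Vlasov equation with a potential $P$, and put $\varrho=\int f\,dv-1$. The equations for mass and momentum give
$$L\varrho-\operatorname{div}(\varrho\nabla P)=|D|^2(\mathcal Mf-P).\tag{4.1}$$
Hence (KE) implies $P=\mathcal Mf$. In particular, a solution that is smooth in $(x,v)$ is also smooth in $t$.

Conversely, suppose that the left side of (4.1) vanishes and that $\varrho=\partial_t\varrho=0$ at $t=0$. Then
$$\varrho(t)=\int_0^t re^{-r|D|}\operatorname{div}(\varrho\nabla P)(t-r)\,dr.\tag{4.2}$$
The operator $re^{-r|D|}\operatorname{div}$ has norm at most one on $L^2$, so $\varrho=0$ by Gronwall's lemma. For the data of Theorem A, (KE) is therefore equivalent to the Vlasov equation coupled with $P=\mathcal Mf$.

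The usual pressure law corresponds to $\partial_t^2$ in place of $L$. Its symbol $\lambda^2\chi$ degenerates when $|\lambda|\ll|k|$, which is the reason for using $L$.

### 4.2 Proof of Theorem A

By the symmetry $(t,v)\mapsto(-t,-v)$, it suffices to treat $t\ge0$. Let $\mathcal K_0$ be the operator of Lemma 3 with amplitudes $\omega\nabla_vf_0$, and take $T\le1/\gamma_0$. Space-time norms are taken on $(0,T)$.

Let $\mathcal B$ be the unit ball of mean-zero functions in $L^2(0,T;H^m)$. Let $f[P]$ solve the Vlasov equation with potential $P$ and datum $f_0$. We seek a fixed point of
$$\Gamma P=(\mathrm{Id}-\mathcal K_0)^{-1}(\mathcal Mf[P]-\mathcal K_0P).$$

*Contraction.* For $P\in\mathcal B$ we have $\|P\|_{L^1H^m}\le T^{1/2}$. The usual energy estimate bounds $f[P]$ in $C([0,T];H^{m-1}_m)$, and the equation gives $f[P]-f_0=O(T^{1/2})$ in $H^{m-2}_{m-1}$. Also $\Psi-v$ and $V-v$ are $O(T^{1/2})$ in $W^{d+5,\infty}$.

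For $P,P'\in\mathcal B$, let $\mathcal K_{P,P'}=\sum q_\omega(D_x)\mathcal T_{G_\omega}$ be given by (2.1), with the flow of $P$ and $B=\nabla_vf[P']$. Its amplitudes are within $O(T^{1/2})$ of those of $\mathcal K_0$ in $W^{d+3,1}$. By Lemma 2(a),
$$\|\mathcal K_{P,P'}-\mathcal K_0\|_{\mathcal H^0\to\mathcal H^0}\le CT^{1/2}.$$
Since $\mathcal M(f[P]-f[P'])=\mathcal K_{P,P'}(P-P')$, it follows that
$$\|\Gamma P-\Gamma P'\|_0\le CT^{1/2}\|P-P'\|_0.\tag{4.3}$$

*High norms.* Let $n\ge m$ and $f=f[P]$ with $P\in\mathcal B$. The following computation is justified by mollification. The constants $C_n$ may depend on $\|f_0\|_{H^n_m}$ and $\|P\|_{L^2H^{n-1}}$.

The vector $\mathbf f$ of all derivatives of $f$ of order $n$ in $(x,v)$ satisfies
$$\partial_t\mathbf f+\{|v|^2/2+P,\mathbf f\}=\mathbf M\mathbf f+(\nabla\partial^\alpha P\cdot\nabla_vf)_{|\alpha|=n}+\mathbf r.$$
Here $\partial^\alpha P=0$ if $\alpha$ contains a velocity derivative. The entries of the matrix $\mathbf M$ are affine in $\nabla^2P$, and Sobolev embedding in $x$ gives
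$$\|\mathbf r\|_{H^0_m}\le C_n\big(\|P\|_{H^n}\|f\|_{H^{n-2}_m}+\|P\|_{H^{n-1}}\|f\|_{H^{n-1}_m}\big).$$
Energy estimates give $\|f\|_{H^{n-2}_m}\le C_n$ and $\|f(t)\|_{H^{n-1}_m}\le C_n(1+\int_0^t\|P\|_{H^n})$.

Along characteristics, the resolvent of $\mathbf M$ over a time $r$ is $\mathrm{Id}+O(C_nr^{1/2})$ in $W^{d+3,\infty}$. Duhamel's formula and the change of variables in (2.1) therefore give, for $|\alpha|=n$,
$$\partial_x^\alpha\mathcal Mf=\mathcal K_{P,P}\,\partial_x^\alpha P+\sum_{|\beta|=n}\mathcal K_{\alpha\beta}\,\partial_x^\beta P+e_\alpha,\qquad\|e_\alpha(t)\|_{L^2}\le C_n\Big(1+\int_0^t\|P\|_{H^n}\Big).$$
The amplitudes of $\mathcal K_{\alpha\beta}$ are $O(C_nr^{1/2})$. By Lemma 2(a), $\|\mathcal K_{\alpha\beta}\|\le C_n\ell^{1/2}$, where $\ell=\min(T,1/\gamma)$.

Leibniz's rule gives $\|[\partial_x^\alpha,\mathcal K_0]u(t)\|_{L^2}\le C_n\int_0^t\|u\|_{H^n}$. (When all derivatives fall on $\nabla_vf_0$, integrate once by parts in $\xi$.) Moreover,
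$$(\mathrm{Id}-\mathcal K_0)\partial_x^\alpha\Gamma P=\partial_x^\alpha\mathcal Mf-\mathcal K_0\partial_x^\alpha P+[\partial_x^\alpha,\mathcal K_0](\Gamma P-P).$$
With $[P]_n=\sum_{|\alpha|=n}\|\partial_x^\alpha P\|_0$, Proposition 5(a) now yields
$$[\Gamma P]_n\le(CT^{1/2}+C_n\ell^{1/2})[P]_n+C_n\ell\,[\Gamma P]_n+C_nT^{1/2},\tag{4.4}$$
where $C$ does not depend on $n$.

*Conclusion.* Take $n=m$, $\gamma=\gamma_0$ and $T$ small. Then $\Gamma\mathcal B\subset\mathcal B$ by (4.4). Since $\mathcal B$ is closed in $\mathcal H^0$, (4.3) gives a fixed point.

Condition (P0) is open, so it persists on $[0,T]$ for small $T$. Estimate (4.3) uses only low norms and can be restarted at any time. This proves uniqueness.

If $f_0\in\mathcal S$, keep $T$ fixed and take $\gamma$ large depending on $n$. By (4.4) and induction on $n$, the iterates $\Gamma^i0$ are bounded in every $L^2H^n$. Hence $f\in C([0,T];\mathcal S)$, and the relation $P=\mathcal Mf$ gives regularity in time. ∎

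### 4.3 The linearized equation

**Lemma 6.** *Let $f$ be a smooth solution of (KE) on $I\supset[0,T]$ satisfying (P0). Let $S,\varrho,g^{\rm in}$ be smooth, with $\iint S=\int\varrho\,dx=0$ at all times and*
$$\int g^{\rm in}dv=\varrho(0),\qquad\partial_t\varrho(0)+\operatorname{div}\int vg^{\rm in}dv=\int S(0)\,dv.\tag{4.5}$$
*Then there is a smooth solution $(g,\psi)$ on $[0,T]$ of*
$$\partial_tg+\{|v|^2/2+P,g\}=\nabla\psi\cdot\nabla_vf+S,\qquad\int g\,dv=\varrho,\qquad g(0)=g^{\rm in}.$$

*Proof.* Put $L_Pu=Lu-\operatorname{div}(u\nabla P)$ and $S^\sharp=(\partial_t+2|D|)\int S\,dv-\operatorname{div}\int vS\,dv$. For any $\psi$, the solution $g$ of the transport equation satisfies
$$L_P\int g\,dv=|D|^2(\mathcal Mg-\psi)+S^\sharp.$$
We impose $\psi=\mathcal Mg+|D|^{-2}(S^\sharp-L_P\varrho)$. By (2.2), on a first interval of length at most $\delta$ this reads $(\mathrm{Id}-\mathcal K)\psi=$ a given smooth function. Proposition 5(a) solves it.

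The commutators of $\mathcal K$ with $\partial_x$ are bounded by Lemma 2(a), so difference quotients give smoothness in $x$. The equations then give smoothness in $t$.

Now $L_P(\int g\,dv-\varrho)=0$, with zero initial data by (4.5). Thus $\int g\,dv=\varrho$, as in (4.2). In particular (4.5) holds at the end of the interval, and we can repeat the argument. ∎

## 5. Approximate solutions

Let $\theta\in\mathbb R/2\pi\mathbb Z$. A bar denotes the mean in $\theta$, and $\tilde u=u-\bar u$. Put $\mathsf d=\partial_\theta+\varepsilon\partial_t$. Consider expansions
$$g=\sum\varepsilon^ng_n(t,\theta,x,p),\qquad U=\sum\varepsilon^nU_n(t,\theta,x),\qquad\Pi=\sum\varepsilon^nP_n(t,x),$$
where the $U_n$ are gradients with $\bar U_n=0$. Put $\Phi=\Pi-\frac12\overline{|U|^2}$ and define, at $\theta=t/\varepsilon$,
$$f^a=g(t,\theta,x,v-U),\qquad E^a=\varepsilon^{-1}\mathsf dU-\nabla\Phi.\tag{5.1}$$
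In the variables $(x,p)=(x,v-U)$, motion in the field $E^a$ has the Hamiltonian
$$\mathsf H=\tfrac12|p+U|^2+\Phi=\tfrac12|p|^2+\Pi+p\cdot U+\tfrac12\widetilde{|U|^2}.\tag{5.2}$$

**Proposition 7.** *Let $f$ be as in Lemma 6, let $U^{\rm in},h,A$ be smooth and as in Theorem B, and let $K\ge1$. There are smooth profiles of orders $n\le K$ on $[0,T]$, with*
$$g_0=f,\qquad P_0=P,\qquad U_0=\operatorname{Re}(Ae^{i\theta}),$$
*such that (5.1) solves (VP), with datum $f(0,x,v-U^{\rm in})+\varepsilon h$, up to errors $O(\varepsilon^K)$. The errors are measured in $\|\cdot\|_*$ for the Vlasov equation and the datum, and in $L^\infty$ for the Poisson equation. All bounds are uniform for bounded $U^{\rm in}$ and $h$.*

*Proof.* Let $\rho=\int g\,dp$ and $J=\int(p+U)g\,dp$. We solve, order by order in $\varepsilon$,
$$\mathsf dg+\varepsilon\{\mathsf H,g\}=0,\tag{5.3}$$
$$\bar\rho=1-\varepsilon^2\Delta\Phi,\tag{5.4}$$
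$$\mathsf d^2U+\mathbb Q\tilde J=0,\tag{5.5}$$
$$g=f(0,x,p+U-U^{\rm in})+\varepsilon h(x,p+U)\quad\text{at }t=\theta=0.\tag{5.6}$$

Equation (5.3) is the Vlasov equation, and it implies $\mathsf d\rho+\varepsilon\operatorname{div}J=0$. With (5.5) this gives $\mathsf d(\tilde\rho-\varepsilon\,\mathsf d\operatorname{div}U)=0$. Since $\mathsf d$ is injective on series with zero mean, $\tilde\rho=\varepsilon\,\mathsf d\operatorname{div}U$. Together with (5.4), this is the Poisson equation. So it suffices to solve (5.3)–(5.6) and truncate.

All profiles will be trigonometric polynomials in $\theta$. Stage $n$ has four steps. At stage $0$, the first two consist of taking $g_0=f$, $P_0=P$ and $U_0=\operatorname{Re}(A_0e^{i\theta})$, with $\operatorname{Re}A_0(0)=U^{\rm in}$.

*Step 1.* At order $n$, equations (5.3) and (5.4) express $\tilde g_n$ and $\bar\rho_n$ through profiles of lower order. Equation (5.5) then prescribes $(\partial_\theta^2+1)U_n$. The right side has no first harmonic, by Step 4 of the previous stage. This determines $U_n$ up to a term $W=\operatorname{Re}(A_ne^{i\theta})$, with $A_n$ a complex gradient.

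*Step 2.* The mean of (5.3) at order $n+1$ is the equation of Lemma 6 for $(\bar g_n,P_n)$, with $\varrho=\bar\rho_n$. Its source is a sum of brackets, so it has zero integral. The source does not involve $U_n$, because $\bar{\mathsf H}=|p|^2/2+\Pi$ and $\tilde g_0=0$. By (5.6),
$$\bar g_n(0)=\operatorname{Re}A_n(0)\cdot\nabla_pf(0)+\text{known terms}.$$
The first condition in (4.5) holds by Step 3 of the previous stage. The second prescribes $\operatorname{div}\operatorname{Re}A_n(0)$ as a known function of zero mean. We choose $\operatorname{Re}A_n(0)$ accordingly and apply Lemma 6.

*Step 3.* Integrated in $p$, condition (5.6) at order $n+1$ says that $\rho_{n+1}|_{t=\theta=0}$ equals $\int h\,dv$ if $n=0$, and $0$ otherwise. The mean $\bar\rho_{n+1}$ is known from (5.4), and $\partial_\theta\rho_{n+1}=-\operatorname{div}W+\text{known terms}$. So this condition prescribes $\operatorname{div}\operatorname{Im}A_n(0)$ as a known function of zero mean, which fixes $\operatorname{Im}A_n(0)$. For $n=0$ it gives $-\operatorname{div}\operatorname{Im}A_0(0)=\int h\,dv$.

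*Step 4.* We cancel the first harmonic of (5.5) at order $n+1$. The functions $U_0$ and $\rho_1=-\partial_\theta^{-1}\operatorname{div}U_0$ are pure first harmonics. So the contributions of $W$ through $\widetilde{|U|^2}$, $\rho_1U_n$ and $\rho_{n+1}U_0$ contain only even harmonics.

Two contributions of $W$ remain. One is $2\partial_t\partial_\theta W$. The other comes from $\int p\,g_{n+1}dp$ and equals
$$-\partial_\theta^{-1}\mathbb Q\int p\,\{p\cdot W,f\}\,dp=-\partial_\theta^{-1}\mathbb Q\Big(\sum_l\partial_l(W_lj)+j\cdot\nabla W\Big)=2\partial_\theta\mathbb Q(j\cdot\nabla W).$$
We used that $W$ is a gradient, that $\operatorname{div}j=0$, and that $\partial_\theta^{-1}W=-\partial_\theta W$. The condition is therefore
$$\partial_tA_n+\mathbb Q(j\cdot\nabla A_n)=\text{a known gradient},$$
and the right side is zero for $n=0$. The operator $\mathbb Q(j\cdot\nabla)$ is skew-symmetric on gradients, and $\mathbb Q$ commutes with derivatives. The usual energy estimates give a smooth solution on $[0,T]$, with $A_0=A$. ∎

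## 6. Proof of Theorem B

Let $n_T=\lceil T/\delta\rceil$ and $q=2d+4$. Fix $N\ge(n_T+2)q$; this choice can be made to depend only on $d$ and $\Lambda$. Let $(f^a,E^a)$ be given by Proposition 7 with $K=N$.

We use the standard local theory for (VP). A nonnegative datum of mass one with finite norm $\|\cdot\|_*$ has a local solution with bounded density, transported by its log-Lipschitz flow. The solution is unique [15], and it continues as long as $\int\|E^\varepsilon\|_\infty dt$ is finite. So it suffices to prove an a priori estimate.

### 6.1 The oscillating frame

Choose $\Xi(t,\theta,y)$ with $\partial_\theta\Xi=\frac12\widetilde{|U_0|^2}$ and $\bar\Xi=0$. At $\theta=t/\varepsilon$, define $(y,w)$ by
$$x=\Theta(t,y)=y+\varepsilon\operatorname{Im}\big(A(t,y)e^{it/\varepsilon}\big),\qquad w=(\partial_y\Theta)^{\mathsf T}p+\varepsilon\nabla\Xi.$$
Then
$$p\cdot dx-\mathsf H\,dt=w\cdot dy-\mathsf H^\varepsilon dt-d(\varepsilon\Xi),\qquad\mathsf H^\varepsilon=\mathsf H-p\cdot\partial_t\Theta-\mathsf d\Xi.$$
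So the change of variables is canonical, with new Hamiltonian $\mathsf H^\varepsilon$. Since $\partial_t\Theta=U_0+O(\varepsilon)$, the oscillating terms of (5.2) cancel at leading order:
$$\mathsf H^\varepsilon=\tfrac12|w|^2+P(t,y)+\varepsilon\mathsf H_1,\qquad f^a=f(t,y,w)+O(\varepsilon).\tag{6.1}$$
Here $\mathsf H_1$ is a polynomial of degree at most two in $w$. Its coefficients, and those of $\varepsilon\partial_t\mathsf H_1$, are smooth in $y$ uniformly in $t$ and $\varepsilon$. The estimate on $f^a$ holds with derivatives in $(y,w)$ and with moments. The weights $\langle v\rangle,\langle p\rangle,\langle w\rangle$ are comparable.

Multiplying the Poisson equation by $\det\partial_y\Theta$ turns $dv$ into $dw$. It turns $\Delta_x$ into $\operatorname{div}_y(\mathsf a\nabla_y)$, where $\mathsf a=\mathrm{Id}+O(\varepsilon)$ together with its derivatives in $y$.

From now on we multiply $f^a$ by a smooth function of $\varepsilon^{1/4}w$, equal to one near $0$ and supported in the unit ball. Because $f^a$ has many moments, this preserves (6.1) and the $O(\varepsilon^N)$ errors.

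Let $Z^\varepsilon$ be the flow obtained by cutting off $\mathsf H_1$ between $|w|=3\varepsilon^{-1/4}$ and $|w|=4\varepsilon^{-1/4}$. Let $Z^0$ be the flow of $|w|^2/2+P$. Velocities change by $O(1)$ along both flows. In particular, $Z^\varepsilon$ agrees with the flow of $\mathsf H^\varepsilon$ on trajectories that meet $\{|w|\le2\varepsilon^{-1/4}\}$. Gronwall's lemma gives
$$|\partial_{y,w}^\alpha(Z^\varepsilon-Z^0)|+|\partial_{y,w}^\alpha(\Psi^\varepsilon-\Psi^0)|\le C_\alpha\min\big(\varepsilon\langle w\rangle^2,\varepsilon^{1/2}\big).\tag{6.2}$$
For the second term we used that $\Psi$ is the time average, along the trajectory, of the $w$-gradient of the Hamiltonian.

### 6.2 The linear estimate

**Lemma 8.** *Let $[t_0,t_1]\subset[0,T]$ have length at most $\delta$. Let $\psi\in L^2_tH^1_y$ have zero mean, and suppose that on this interval*
$$\partial_tg+\{\mathsf H^\varepsilon,g\}=\nabla\psi\cdot\nabla_wf^a,\quad g(t_0)=0,\qquad-\varepsilon^2\operatorname{div}(\mathsf a\nabla\psi)=\int g\,dw+\nu.$$
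*Then, for small $\varepsilon$,*
$$\|\nabla\psi\|_{L^2_{t,y}}\le C\varepsilon^{-4}\|\nu\|_{L^2_tH^{-1}_y}.$$

*Proof.* Let $G_\omega$ be the amplitudes of the response operator $\mathcal K$ of $f$. By (6.2), formula (2.1) applies to $g$. By (6.1) and (6.2), the resulting amplitudes differ from $G_\omega$ by $O(\varepsilon)$ in $W^{d+3,1}$, uniformly in $t$ and $r$. Lemma 2(a) needs no regularity in time, so
$$\int\omega g\,dw=\mathcal T_{G_\omega}\psi+\varepsilon\mathcal E_\omega\psi,\tag{6.3}$$
with $\mathcal E_\omega$ causal and bounded on $\mathcal H^0$, uniformly in $\varepsilon$ and $\gamma$. Here and below, remainders defined only on $[t_0,t_1]$ are extended by zero.

Put $\rho=\int g\,dw$ and
$$\mathsf v=\nabla_w\mathsf H^\varepsilon,\qquad\mathsf b=\int f^a\,\nabla_w\mathsf v\,dw,\qquad\mathsf c=\partial_t\mathsf v+\{\mathsf H^\varepsilon,\mathsf v\}.$$
By (6.1), $\mathsf v-w$ is affine in $w$ with $O(\varepsilon)$ coefficients, $\mathsf b=\mathrm{Id}+O(\varepsilon)$, and $\mathsf c$ is a quadratic polynomial in $w$ with $O(1)$ coefficients. These bounds hold with derivatives in $y$. The equations for $\rho$ and $\int\mathsf vg\,dw$ give
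$$L\rho=\operatorname{div}(\mathsf b\nabla\psi)+\Big[|D|^2\rho-2|D|\operatorname{div}\!\int\mathsf vg+\operatorname{div}\operatorname{div}\!\int\mathsf v\otimes\mathsf v\,g\Big]-\operatorname{div}\!\int\mathsf cg .$$

Apply $|D|^{-2}$ to the three terms on the right.

* The first becomes $-\psi$, up to an operator of norm $O(\varepsilon)$ on $\mathcal H^0$.
* By (6.3), the second becomes $\mathcal K\psi$, up to an operator of norm $O(\varepsilon)$.
* The third is admissible. Indeed, Lemma 2(b) writes $\mathcal T_{G_\omega}$ as $\operatorname{div}\operatorname{Op}(c)+\operatorname{Op}(c'')$ with $c,c''\in S^{-1}$. So $\mathcal T_{G_\omega}$ maps $\mathcal H^{-1}$ into $e^{\gamma t}L^2_tH^{-1}_y$, and multiplication by the coefficients of $\mathsf c$ preserves this space. The contribution of $\varepsilon\mathcal E_\omega$ has norm $O(\varepsilon)$.

With Lemma 3 we conclude that
$$-|D|^{-2}L\rho=\mathcal N\psi,\qquad\mathcal N=L\operatorname{Op}(\chi)+\text{an admissible operator}.$$

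Let $\mathsf B=\mathrm{Id}+\Delta^{-1}\operatorname{div}((\mathsf a-\mathrm{Id})\nabla\,\cdot\,)$, which is $\mathrm{Id}+O(\varepsilon)$ on $L^2_y$. Put $\varphi=\varepsilon^{-2}|D|^{-2}\rho$ and $\nu'=\varepsilon^{-2}|D|^{-2}\nu$. The Poisson equation says that $\mathsf B\psi=\varphi+\nu'$. Hence
$$(\varepsilon^2L+\mathcal N\mathsf B^{-1})\varphi=-\mathcal N\mathsf B^{-1}\nu'.$$

Since $g(t_0)=0$, this identity holds on $(-\infty,t_1)$ after extension by zero to $t<t_0$. In particular $L\varphi\in L^2$ there, so $\varphi$ is the restriction of a function in $\mathcal H^2$. The operator on the left has the form considered in Proposition 5(b).

Fix $\gamma=\gamma_0$. By (3.2) and causality, $\|\varphi\|\le C\varepsilon^{-1}\|\nu'\|$ in $L^2([t_0,t_1]\times\mathbb T^d)$. Using (6.3) once more,
$$\|\psi\|+\|\rho\|\le C\varepsilon^{-3}\|\nu\|_{L^2_tH^{-1}_y}.$$
Testing the Poisson equation against $\psi$ gives
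$$\varepsilon^2\|\nabla\psi\|^2\le C\big(\|\rho\|\|\psi\|+\|\nu\|_{L^2_tH^{-1}_y}\|\nabla\psi\|\big),$$
and the lemma follows. ∎

### 6.3 The nonlinear estimate

Let $g=f^\varepsilon-f^a$, and let $\psi$ be the potential of $E^\varepsilon-E^a$, normalized to have zero mean in $y$. In the variables $(y,w)$,
$$\partial_tg+\{\mathsf H^\varepsilon+\psi,g\}=\nabla\psi\cdot\nabla_wf^a+O(\varepsilon^N),\qquad-\varepsilon^2\operatorname{div}(\mathsf a\nabla\psi)=\int g\,dw+O(\varepsilon^N).$$
Work on an interval of length at most $\delta$ starting at $t_0$, and set
$$\eta=\|g(t_0)\|_*+\varepsilon^N,\qquad Y(t)=\int_{t_0}^t\|\nabla\psi\|_\infty\,ds.$$
We argue for as long as $Y\le1$. By (5.2), $|\dot p|\le C(\langle p\rangle+|\nabla\psi|)$ along the true flow. So that flow changes $\langle w\rangle$ by at most a bounded factor.

Let $g_1$ and $g_2$ solve the transport equations with source $\nabla\psi\cdot\nabla_wf^a$ and zero data at $t_0$, for the Hamiltonians $\mathsf H^\varepsilon$ and $\mathsf H^\varepsilon+\psi$ respectively. Both are supported in $|w|\le2\varepsilon^{-1/4}$. Integration along the true flow gives
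$$\|g-g_2\|_*\le C\eta,\qquad\|g_2\|_*\le CY.\tag{6.4}$$

The difference $g_2-g_1$ is transported by $\mathsf H^\varepsilon$, with source $\operatorname{div}_w(g_2\nabla\psi)$. Let $X^\varepsilon$ be the position component of $Z^\varepsilon$. For a test function $u(y)$,
$$\iint u\,(g_2-g_1)(t)=-\int_{t_0}^t\!\iint g_2\,\nabla\psi\cdot\nabla_w\big[u(X^\varepsilon(t;s,y,w))\big]\,dy\,dw\,ds.$$
The flow $Z^\varepsilon$ is uniformly Lipschitz, preserves measure, and changes $w$ by $O(1)$. So the right side is at most $CY^2\|\nabla u\|_{L^1}$ in absolute value.

Thus $(g_1,\psi)$ satisfies the hypotheses of Lemma 8 with $\|\nu\|_{H^{-1}_y}\le C(\eta+Y^2)$. It follows that
$$\|\nabla\psi\|_{L^2([t_0,t]\times\mathbb T^d)}\le C\varepsilon^{-4}\big(\eta+Y(t)^2\big).$$

Elliptic regularity and (6.4) give $\|\nabla\psi\|_{C^{1/2}}\le C\varepsilon^{-2}(\eta+Y)$. Comparing $\nabla\psi$ with its averages on balls of radius $\varepsilon^4$, we get
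$$Y'=\|\nabla\psi\|_\infty\le C(\eta+Y)+C\varepsilon^{-2d}\|\nabla\psi\|_{L^2_y}.$$
Gronwall's lemma then gives $Y\le C\varepsilon^{-q}(\eta+Y^2)$. If $\eta\le\varepsilon^{2q+1}$ and $\varepsilon$ is small, a continuity argument yields
$$Y+\|g\|_*\le C\varepsilon^{-q}\eta$$
on the whole interval.

At time zero, $\eta\le C\varepsilon^N$. Since $N\ge(n_T+2)q$, we can apply this estimate on $n_T$ consecutive intervals. On $[0,T]$ we obtain
$$\|f^\varepsilon-f^a\|_*\le C\varepsilon^{2q},\qquad\|E^\varepsilon-E^a\|_\infty\le C\varepsilon^{2q-2}.$$
Finally, $f^a=f(t,x,v-U_0)+O(\varepsilon)$ and $\varepsilon E^a=\partial_\theta U_0+O(\varepsilon)$. This proves (1.1). ∎

## 7. Proof of Theorem C

We compare upper and lower bounds at rates close to the maximal growth rate, a device familiar from ill-posedness proofs such as [11].

Let $\sigma_*>0$ be the largest value of $\operatorname{Re}\lambda$ among the zeros $(x,\lambda,k)$ of $1+\chi_{f(0,x,\cdot)}(\lambda,k)$. Since $\chi\to0$ at infinity, it is attained at some $(x_0,\lambda_0,k_0)$. Necessarily $k_0\ne0$. Fix a small $\eta\in(0,\sigma_*)$ and put $\sigma=\sigma_*+\eta$.

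**The data.** Take a nonzero real $a\in C_c^\infty(\mathbb R^d)$. Let $\mathbf e$ be the gradient of
$$a\big((x-x_0)/\sqrt\varepsilon\big)\,e^{ik_0\cdot(x-x_0)/\varepsilon},$$
normalized in $L^2$. Set
$$f_0^\varepsilon=f(0,x,v-\beta\operatorname{Re}\mathbf e),\qquad\beta=\varepsilon^{N'},\quad N'=2N+d+1.$$
Since $\|\mathbf e\|_{W^{N,\infty}}\le C\varepsilon^{-N-d/4}$, these data have the stated properties for small $\varepsilon$.

Suppose that $\|\varepsilon E^\varepsilon\|_\infty\le\varepsilon^\kappa$ for $t\le\sqrt\varepsilon$, as long as the solution exists. Then the solution exists on that whole interval. We derive a contradiction along a sequence $\varepsilon\to0$.

**A Volterra equation.** Apply Proposition 7 with $U^{\rm in}=0$, $h=0$ and $K=N'+2$. Then $E^a=O(1)$, and $f^a=f(0)+O(\sqrt\varepsilon)$ for $t\le\sqrt\varepsilon$. Put $s=t/\varepsilon$, $g=f^\varepsilon-f^a$ and $F=\varepsilon(E^\varepsilon-E^a)$. Up to errors $O(\varepsilon^2\beta)$ in $H^0_d$ and $L^2_x$,
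$$(\partial_s+\varepsilon v\cdot\nabla_x)g=-\operatorname{div}_v(Ff^a+\varepsilon E^\varepsilon g),\qquad\varepsilon\operatorname{div}F=\int g\,dv,$$
$$g(0)=-\beta\operatorname{div}_v\big(f(0)\operatorname{Re}\mathbf e\big).$$

Let $\|\cdot\|_\sigma$ be the $L^2$ norm in all variables, for $0\le s\le\varepsilon^{-1/2}$, with measure $e^{-2\sigma s}ds$ in time. The energy estimate for $g$ gives $\|\langle v\rangle^dg\|_\sigma\le C(\|F\|_\sigma+\beta)$. Define
$$\mathsf K(s)u(x)=s\int(f(0)\,u)(x-\varepsilon sv,v)\,dv.$$
Duhamel's formula for free transport, followed by an integration by parts in $v$, gives
$$F+\mathbb Q\mathsf K*F=-\beta\,\mathbb Q\mathsf K\operatorname{Re}\mathbf e+R,\qquad\|R\|_\sigma\le C\varepsilon^\kappa(\|F\|_\sigma+\beta),\tag{7.1}$$
where $*$ is convolution on $s\geq0$.

Write $f(0)=\sum_lf_l(v)e^{il\cdot x}$, so that $\mathsf K(s)=s\sum_l\hat f_l(\varepsilon sD_x)e^{il\cdot x}$. For $l\ne0$ we have $\hat f_l(0)=0$, because the density is constant. Also $|k|\,|\mathbb Q(k)-\mathbb Q(k-l)|\le C|l|$. Therefore $\|[\mathbb Q,\mathsf K(s)]\|\le C\varepsilon s^2$. As $F$ and $\mathbf e$ are gradients, we may delete $\mathbb Q$ from (7.1).

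**Upper bound.** The Laplace transform of $\mathsf K$ is the semiclassical operator, in right quantization, with symbol $\chi_{f(0,x,\cdot)}(\lambda,k)$. For $\operatorname{Re}\lambda\ge\sigma$, this symbol has bounded derivatives and $|1+\chi|\ge c$. For small $\varepsilon$, the semiclassical parametrix [18, Ch. 4] therefore inverts the Laplace transform of $\mathrm{Id}+\mathsf K*$. The inverse is bounded and holomorphic on this half-plane.

By the Paley–Wiener theorem, $\mathrm{Id}+\mathsf K*$ has a causal inverse that is bounded for $\|\cdot\|_\sigma$, uniformly in $\varepsilon$. So (7.1) gives $\|F\|_\sigma\le C\beta$.

**Lower bound.** Let $\mu=f(0,x_0,\cdot)$ and $K_0(s)=s\hat\mu(sk_0)$. The definition of $\mathbf e$ gives
$$\big\|\mathsf K(s)^*\mathbf e-\overline{K_0(s)}\,\mathbf e\big\|_{L^2}\le C\sqrt\varepsilon\,\langle s\rangle^2,\qquad(\operatorname{Re}\mathbf e,\mathbf e)_{L^2}=\tfrac12+O(\sqrt\varepsilon),$$
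where the bar now denotes complex conjugation. Hence $z=(F,\mathbf e)_{L^2}$ satisfies $z+K_0*z=-\frac\beta2K_0+O(\varepsilon^\kappa\beta)$ in the norm $\|\cdot\|_\sigma$. Let $z_0$ solve $z_0+K_0*z_0=K_0$. The same Paley–Wiener argument gives
$$\|z+\tfrac\beta2z_0\|_\sigma\le C\varepsilon^\kappa\beta.$$

The Laplace transform of $z_0$ is $\chi_\mu/(1+\chi_\mu)$ at $k=k_0$, which has a pole at $\lambda_0$. So there are times $s_i\to\infty$ with $\|z_0\|_{L^2(0,s_i)}\ge e^{(\sigma_*-\eta)s_i}$. Define $\varepsilon=\varepsilon_i$ by $\varepsilon^\kappa=e^{-3\eta s_i}$. For large $i$ we have $s_i\le\varepsilon^{-1/2}$ and
$$\|z\|_{L^2(0,s_i)}\ge\beta\Big(\tfrac12e^{(\sigma_*-\eta)s_i}-Ce^{(\sigma_*-2\eta)s_i}\Big)\ge\tfrac14\,\varepsilon^{N'-\kappa(\sigma_*-\eta)/(3\eta)}.$$
If $\eta$ was chosen small enough, this exceeds $1/\varepsilon$. But our assumption gives $|z|\le C$, so $\|z\|_{L^2(0,s_i)}\le C\varepsilon^{-1/4}$. This is a contradiction. ∎

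## 8. Proof of Proposition D

For $|k|=1$, let $\mu_k(u)=\int_{k\cdot v=u}\mu$ be the marginal of $\mu$. Then
$$\chi_\mu(\lambda,k)=-i\int\frac{\mu_k'(u)}{\lambda+iu}\,du,\qquad\operatorname{Im}\chi_\mu(i\tau,k)=-\pi\mu_k'(-\tau).\tag{8.1}$$
Assume (P0). We have $2\operatorname{Re}b\,\operatorname{Im}b=-\operatorname{Im}\chi_\mu/|\chi_\mu|^2$. By (3.1), $\operatorname{Im}b(i\tau,k)$ has the sign of $\tau$ for large $|\tau|$. So for $|u|\ge R_1$, with $R_1$ locally uniform in $\mu$,
$$\operatorname{Re}b(-iu,k)\ge0\iff u\,\mu_k'(u)\le0.\tag{8.2}$$

**(a)** Write $f(t)=f_0(X,V)$, where $(X,V)$ are the backward characteristics. The quantities $V-v$, $\partial_vV-\mathrm{Id}$ and $\partial_vX$ are $O(t)$, uniformly in $(x,v)$. For $|v|\ge R+1$ and small $|t|$, the second hypothesis gives
$$v\cdot\nabla_vf=(1+O(t))\,V\cdot\nabla_vf_0(X,V)\le-(d-1)f.$$
For $\mu=f(t,x,\cdot)$ and $|u|\ge R+1$, integration by parts on the hyperplane yields
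$$u\mu_k'(u)=\int_{k\cdot v=u}\big(v\cdot\nabla_v\mu+(d-1)\mu\big)\le0.$$

By (8.2), $\operatorname{Re}b(i\tau,k)\ge0$ for $|\tau|\ge\max(R+1,R_1)$. On the remaining compact set of $(x,\tau,k)$, the first hypothesis and Lemma 4 give $\operatorname{Re}b>0$ at $t=0$. This persists for small $|t|$, as does (P0). Lemma 4 now gives (P1).

**The example (1.2).** The first hypothesis of (a) holds whenever each marginal satisfies $(u-u_0)\mu_k'(u)<0$ for $u\ne u_0$, with some $u_0$. Indeed, for $\operatorname{Re}\lambda>0$,
$$\operatorname{Re}\big[(\lambda+iu_0)\chi_\mu\big]=\operatorname{Re}\int\frac{-(u-u_0)\mu_k'(u)}{\lambda+iu}\,du>0.$$
On the imaginary axis, (8.1) shows that $\chi_\mu$ is real only at $\lambda=-iu_0$, where it is positive. This applies to (1.2) and to local Maxwellians. The second hypothesis holds for (1.2) because the hotter Maxwellian, whose temperature is constant, dominates at large $|v|$.

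**(b)** By the preceding paragraph, (P0) holds at $t=0$, and hence for small $|t|$. Fix $x$ and a small $t\ne0$. Uniformly in $v$ we have $X=x-tv+O(t^2)$ and $V=v+O(t)$. Therefore
$$-2v^{-2}\log f(t,x,v)=1/\vartheta(X)+o(1)\qquad(v\to+\infty).$$

There is a length $\ell$ such that $X$ covers the circle on every $v$-interval of length $\ell$. So there are arbitrarily large $v_1<v_2\le v_1+\ell$ at which $\vartheta(X)$ is minimal and maximal, respectively. For these, $f(t,x,v_2)>f(t,x,v_1)$. Thus $\partial_vf>0$ at arbitrarily large $v$, and (P1) fails by (8.2) and Lemma 4. ∎
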